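\documentclass[11pt]{amsart}

\usepackage{enumitem}
\usepackage{amssymb,mathtools,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\defn}[1]{\textbf{#1}}
\numberwithin{equation}{section}

\title{Recurrence of balanced excited walks in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An excited random walk is balanced if each of its steps has conditional mean zero. We prove that a balanced excited walk on $\Z^2$ with bounded steps is recurrent in every stationary, uniformly elliptic environment. The law of the $i$th departure from a site may depend on~$i$ in any way, and also on the earlier departures from that site. This extends the recurrence theorem for balanced random walk in random environment to walks with memory. It also shows that the horizontal--vertical walk is recurrent for every flip probability $q>0$, which \citet{Chan2023} proved for $q>1/3$. The proof uses a representation of the local times as a potential plus a martingale, similar to one that \citet{BNPS2026} used for centrally excited walks.
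\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Fix $\rho\geq1$ and let $\mathcal D\coloneqq\{e\in\Z^2:|e|\leq\rho\}$. Give every site $z\in\Z^2$ a \defn{stack} of instructions $\xi_z(1),\xi_z(2),\ldots\in\mathcal D$. The \defn{excited walk} $Z_0=0,Z_1,Z_2,\ldots$ steps by~$\xi_z(i)$ on its $i$th departure from~$z$. An \defn{environment}~$\omega$ assigns a probability measure~$\omega_z$ on~$\mathcal D^{\mathbb N}$ to every site. Under the law~$P_\omega$, the stacks are independent and the stack at~$z$ has law~$\omega_z$. The environment is \defn{balanced} if
\begin{equation*}
E_\omega\bigl(\xi_z(i)\bigm|\xi_z(1),\ldots,\xi_z(i-1)\bigr)=0\qquad\text{for all }z\in\Z^2\text{ and }i\geq1\, ,
\end{equation*}
in which case the walk is a martingale under~$P_\omega$.

If the instructions within each stack are i.i.d., then the walk is a Markov chain. In the nearest-neighbor case this chain is known to be recurrent when the environment is balanced, stationary and uniformly elliptic \citep[Theorem~3.3.22]{Zeitouni2004}. \citet{BKS2011} began the study of balanced walks whose steps change law from one visit to the next; see \citet{KosyginaZerner2013} for the general model and its open problems. To our knowledge, it has been open whether planar recurrence survives such memory, even in i.i.d.\ uniformly elliptic environments. The known results concern perturbations of simple random walk \citep{Qin2026a} and one two-state rule in part of its parameter range \citep{Chan2023}. We prove recurrence in general, with no independence or mixing assumption on the environment.

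\subsection{Recurrence}

Fix $\eps>0$ and a set $\mathcal E\subset\mathcal D$ such that every element of~$\Z^2$ is a sum of elements of~$\mathcal E$; the four unit vectors are the main example. The \defn{defect} of the stack at~$z$ is
\begin{equation}\label{eq:defect}
K_z\coloneqq\sup_{n\geq0}\,\max_{e\in\mathcal E}\,\bigl(\eps n-|\{i\leq n:\xi_z(i)=e\}|\bigr)\, .
\end{equation}
Thus every $e\in\mathcal E$ occurs at least $\eps n-K_z$ times among the first~$n$ instructions at~$z$. A random environment is \defn{stationary} if its law is invariant under the translations of~$\Z^2$. We write $\P$ and~$\E$ for probability and expectation over both the environment and the stacks.

\begin{theorem}[Recurrence]\label{thm:recurrence}
Let $\omega$ be a stationary random environment that is almost surely balanced, and suppose that $\E K_0^2<\infty$. Then, almost surely, the excited walk visits every site of~$\Z^2$ infinitely often.
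\end{theorem}

The theorem applies to an environment that is the same at all sites. It also applies to a periodic environment, which becomes stationary after a uniformly random shift.

\subsection{Cookie walks and walks with local memory}

Call the $i$th instruction at~$z$ \defn{elliptic} if, given the earlier instructions at~$z$, it equals each $e\in\mathcal E$ with $P_\omega$-probability at least~$2\eps$. Let $m_z$ be the least $m\geq0$ such that all instructions at~$z$ with index $i>m$ are elliptic.

In the \defn{horizontal--vertical walk} with flip probability~$q$, every site carries one of the two coordinate axes as a label. Before each step, the label at the current site is changed with probability~$q$. The walk then takes a symmetric unit step along the axis given by that label.

\begin{theorem}[Three classes of recurrent walks]\label{thm:classes}
In each of the following cases the walk almost surely visits every site of~$\Z^2$ infinitely often.
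\begin{enumerate}[label=\textup{(\roman*)}]
\item \underline{\emph{Uniform ellipticity}}: the environment is stationary and balanced, and every instruction is elliptic.
\item \underline{\emph{Finitely many degenerate instructions}}: the environment is stationary and balanced, and $\E m_0^2<\infty$.
\item \underline{\emph{Horizontal--vertical walk}}: $0<q\leq1$, and the initial labels form an arbitrary stationary field.
\end{enumerate}
\end{theorem}

Part~(i) covers balanced multi-excited, or cookie, walks with infinitely many cookies at each site. Part~(ii) contains the recurrence of the walk $M(2,1,2)$ of \citet{Qin2026a}, which steps horizontally on first departures and like simple random walk afterwards. Part~(iii) was known for $q>1/3$ and independent uniform labels \citep{Chan2023}.

\subsection{Environments that are not stationary}

Stationarity cannot be dropped, since a uniformly elliptic planar Markov chain with bounded steps and zero drift can be transient \citep{MPW2017}. However, Theorem~\ref{thm:recurrence} restricts every such example. By the \defn{walk from~$z$} we mean the walk that starts at~$z$ and reads the stacks from their first instructions.

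\begin{theorem}[Most starting points]\label{thm:most}
For every $k\geq1$ and $\delta>0$ there exists $n(k,\delta,\rho,\mathcal E,\eps)<\infty$ with the following property. If $\omega$ is a deterministic balanced environment in which every instruction is elliptic, and $Q\subset\Z^2$ is a square of side at least~$n$, then
\begin{equation*}
\frac1{|Q|}\sum_{z\in Q}P_\omega\bigl(\text{the walk from $z$ returns to $z$ at least $k$ times in $n$ steps}\bigr)\geq1-\delta\, .
\end{equation*}
\end{theorem}

We do not obtain an explicit value of~$n$. Nor do we treat stacks in which all steps are eventually parallel to one line, as in the walk $M(1,1)$ of \citet{BKS2011}; their defect is infinite.

\subsection{Outline of the proofs}\label{sec:outline}

For the centrally excited walk, \citet{BNPS2026} apply Dynkin's formula to the Green function with a variable pole and collect the terms by site. The local time becomes a martingale plus a potential, whose source is the drift spent at first departures. A balanced walk has no drift. A similar computation nevertheless leaves a potential, whose source is now the anisotropic part of the squared steps. We use this identity in steps~1 and~2 below.

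Let $R=2^S$, and stop the walk when it reaches distance~$R$ from the origin or has made $R^2$~steps.
\begin{enumerate}[label=\arabic*.,leftmargin=*]
\item \emph{Second moments} (Section~\ref{sec:moments}). By ellipticity, the $L^2$~norm of the potential is at most a fixed fraction of that of the smoothed local time, up to the defects. So the martingale controls the local time. It follows that the walk cannot spend most of its time on a random set with much fewer than $R^2/S$ sites, or on a set of small density determined by the environment.
\item \emph{Hitting small balls} (Section~\ref{sec:hitting}). We pair the identity with the part of the martingale that comes from the first few departures from each cell. That part has a deterministic bound on its quadratic variation. Together with a recursion over scales, this shows that a typical ball of radius~$2^s$ is hit with probability $O(1/(S+2-s))$.
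\item \emph{Certificates} (Section~\ref{sec:certificates}). If the walk visits~$z$ very often, then the walks from the sites near~$z$ all return at least $k$~times, unless a nearby defect is large. This can be read off from the stacks in a ball $B(z,2^s)$. If recurrence fails, such a certificate exists only with small probability.
\item \emph{Recurrence} (Section~\ref{sec:recurrence}). Given the environment, the certificate is independent of the event that the walk enters $B(z,2^s)$. So step~2 bounds the number of often visited sites by a small multiple of~$R^2/S$, contrary to step~1. The scales~$s$ close to~$S$ cost an extra factor $\log S$, which is affordable for infinitely many~$S$.
\end{enumerate}
Several ingredients have classical origins. The contraction in step~1 is the method of \citet{Cordes1956} for elliptic equations, and the resulting bound on the mean local time is a version of the Aleksandrov--Krylov estimate \citep{Krylov1980}. The comparison of starting points in step~3 is an instance of the abelian property of \citet{DiaconisFulton1991}, close to its use for rotor walks by \citet{AngelHolroyd2012}. The count in step~4 resembles the second-moment form of the Borel--Cantelli lemma \citep{KochenStone1964}.

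\subsection{Related work}

For balanced random walk in a stationary, ergodic and uniformly elliptic environment, \citet{Lawler1982} proved an invariance principle. The proof of planar recurrence in \citet{Zeitouni2004}, which is due to Kesten, relies on it. \citet{GuoZeitouni2012} and \citet{BergerDeuschel2014} weakened the ellipticity assumption. These works use an invariant measure for the environment seen from the walker. Our proof uses neither such a measure nor a scaling limit.

Excited random walk was introduced, with a drift, by \citet{BenjaminiWilson2003}. \citet{BKS2011} proved transience for a balanced version on~$\Z^4$. Further transience results in dimensions three and higher are due to \citet{PPS2013}, \citet{PSS2016}, \citet{PeresQin2026} and \citet{Qin2026b}.

In the plane, \citet{AHR2023} bounded the expected range at time~$n$ by $O(n/\sqrt{\log\log n})$ for a class of martingales that includes the balanced excited walks $M(1,1)$ and $M(2,1,2)$. Step~4 needs the sharp order, so we prove the required bound in Section~\ref{sec:hitting}. \citet{Qin2026a} proved recurrence and range asymptotics for $M(2,1,2)$, and also considered more general balanced cookie perturbations of simple random walk. That paper and \citet{Chan2023} are the closest earlier works. The horizontal--vertical walk belongs to the random walks with local memory of \citet{CGLL2021}, who proved invariance principles for such walks when the initial labels come from a random spanning forest.

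\subsection{Notation and conventions}

\begin{itemize}
\item We write $B(z,r)$ for the open Euclidean ball and $C_z\coloneqq z+[-\frac12,\frac12)^2$ for the cell of $z\in\Z^2$. The symbol $|\cdot|$ denotes length, cardinality or area, and $\|\cdot\|_p$ is the norm of $L^p(\R^2)$ or $\ell^p(\Z^2)$.
\item The local time $\ell_n(z)$ counts the times $j<n$ with $Z_j=z$, and $A_n\coloneqq\{z:\ell_n(z)>0\}$.
\item For an integer $S\geq1$ we put $R\coloneqq2^S$ and
\begin{equation*}
\tau\coloneqq\min\bigl\{R^2,\inf\{j:|Z_j|\geq R\}\bigr\},\qquad \ell\coloneqq\ell_\tau,\qquad A\coloneqq A_\tau\subset B(0,R)\, .
\end{equation*}
\item Constants $c,C>0$ depend at most on $\rho$, $\mathcal E$, $\eps$ and $\E K_0^2$, and their values may vary.
\item In Section~\ref{sec:dynkin} and Lemmas~\ref{lem:first} and~\ref{lem:area}, $X$ is a general martingale, $R\geq2$ is any real number, and the constants are absolute.
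\end{itemize}

\section{Second moments of the local times}\label{sec:moments}

This section carries out step~1 of Section~\ref{sec:outline}.

\begin{proposition}\label{prop:moments}
Under the hypotheses of Theorem~\ref{thm:recurrence}, for every $S\geq1$,
\begin{equation*}
\E\|\ell\|_2^2\leq CR^2S\qquad\text{and}\qquad\E\|E_\omega\ell\|_2^2\leq CR^2\, .
\end{equation*}
\end{proposition}

\subsection{Dynkin's formula}\label{sec:dynkin}

Let $p_t(x)\coloneqq(4\pi t)^{-1}e^{-|x|^2/(4t)}$. We use the truncated Green function $g\coloneqq\int_1^{R^2}p_t\dd t$, which satisfies
\begin{equation*}
\Delta g=p_{R^2}-p_1\qquad\text{and}\qquad
\nabla g(x)=-\frac{x}{2\pi|x|^2}\Bigl(e^{-|x|^2/(4R^2)}-e^{-|x|^2/4}\Bigr)\, .
\end{equation*}
The bound $\|p_t\|_2\leq Ct^{-1/2}$, the formula for $\nabla g$ and rotation invariance give, for all $v,y\in\R^2$,
\begin{equation}\label{eq:green}
\|g\|_2\leq CR,\qquad
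\int_{\R^2}(v\cdot\nabla g)^2=\gamma|v|^2,\qquad
\sum_{z\in\Z^2}\sup_{x\in C_z}|\nabla g(x-y)|^2\leq C\log R\, ,
\end{equation}
where $\gamma$ depends only on~$R$ and $c\log R\leq\gamma\leq C\log R$.

For a square-integrable field~$\nu$ of real symmetric $2\times2$ matrices on~$\R^2$, define the function $\mathcal T\nu$ through its Fourier transform,
\begin{equation*}
\widehat{\mathcal T\nu}(\zeta)\coloneqq\sum_{a,b=1}^2\frac{\zeta_a\zeta_b}{|\zeta|^2}\,\widehat\nu_{ab}(\zeta)\, .
\end{equation*}
This is a sum of second-order Riesz transforms. It is bounded on~$L^2$, and the Calder\'on--Zygmund theorem \citep[Chapters~II and~III]{Stein1970} states that, for $\nu\in L^1\cap L^2$ and $t>0$,
\begin{equation}\label{eq:weak}
\bigl|\{|\mathcal T\nu|>t\}\bigr|\leq C\|\nu\|_1/t\, .
\end{equation}

Let $X_0=0,X_1,\ldots,X_N$ be a martingale in~$\R^2$ with bounded steps $\eta_j\coloneqq X_{j+1}-X_j$, and let $\Sigma\coloneqq\sum_{j<N}|\eta_j|^2$. Define a random function and a random matrix-valued measure by
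\begin{equation*}
M(y)\coloneqq\sum_{j<N}\eta_j\cdot\nabla g(X_j-y)
\qquad\text{and}\qquad
\mu\coloneqq\sum_{j<N}\int_0^1(1-\theta)\,\eta_j\eta_j^{\mathsf T}\,\delta_{X_j+\theta\eta_j}\dd\theta\, .
\end{equation*}
Each entry of~$\mu$ has total variation at most~$\Sigma$. Apply Taylor's formula with integral remainder to each step. Since $g$ is even, this gives
\begin{equation*}
g(X_N-y)-g(y)=M(y)+\sum_{a,b}(\partial_a\partial_bg*\mu_{ab})(y)\, .
\end{equation*}
The last sum equals $\mathcal T(\Delta g*\mu)$, so Dynkin's formula takes the form
\begin{equation}\label{eq:dynkin}
\mathcal T\bigl((p_1-p_{R^2})*\mu\bigr)=M+g-g(X_N-\cdot)\, .
\end{equation}
For each~$y$, the terms of~$M(y)$ are martingale differences. Hence $M(y)$ has mean zero, and by~\eqref{eq:green},
\begin{equation}\label{eq:isometry}
\E\|M\|_2^2=\gamma\,\E\Sigma\, .
\end{equation}

\subsection{The potential of the anisotropic part}

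The function $\tr\nu-2\mathcal T\nu$ depends only on the traceless part of~$\nu$. It is the potential mentioned in Section~\ref{sec:outline}, and the next lemma absorbs it.

\begin{lemma}\label{lem:cordes}
Let $c_0,C_0>0$, and let $u,\kappa\in L^2(\R^2)$ be nonnegative. Let $\nu$ be a field of positive semidefinite matrices with eigenvalues $\lambda_1\geq\lambda_2$, and suppose that $\lambda_2\geq c_0u-\kappa$ and $\tr\nu\leq C_0u$. Then
\begin{equation*}
\|u\|_2\leq C(c_0,C_0)\bigl(\|\kappa\|_2+\|\mathcal T\nu\|_2\bigr)\, .
\end{equation*}
\end{lemma}

\begin{proof}
If $\zeta$ has polar angle~$\vartheta$, then the Fourier transform of $2\mathcal T\nu-\tr\nu$ at~$\zeta$ is
\begin{equation*}
(\widehat\nu_{11}-\widehat\nu_{22})\cos2\vartheta+2\widehat\nu_{12}\sin2\vartheta\, .
\end{equation*}
Since $(\nu_{11}-\nu_{22})^2+4\nu_{12}^2=(\lambda_1-\lambda_2)^2$, the Cauchy--Schwarz inequality and Plancherel's theorem give
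\begin{equation*}
\|\tr\nu-2\mathcal T\nu\|_2\leq\|\lambda_1-\lambda_2\|_2\, .
\end{equation*}
With $\beta\coloneqq\min\{1,2c_0/C_0\}$, the hypotheses imply $0\leq\lambda_1-\lambda_2=\tr\nu-2\lambda_2\leq(1-\beta)\tr\nu+2\kappa$. Therefore $\beta\|\tr\nu\|_2\leq2\|\kappa\|_2+2\|\mathcal T\nu\|_2$. The lemma follows because $c_0u\leq\tr\nu+\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
Fix~$\omega$, and apply Section~\ref{sec:dynkin} under~$P_\omega$ to $X_j\coloneqq Z_{\min\{j,\tau\}}$ with $N\coloneqq R^2$. Then $\Sigma\leq\rho^2R^2$. Let $\chi(x)\coloneqq e^{-|x|}$, and note that $c\chi\leq\chi*p_1\leq C\chi$. Put
\begin{equation*}
\nu\coloneqq\chi*p_1*\mu,\qquad
u(y)\coloneqq\sum_{|z|<R}\ell(z)\chi(y-z),\qquad
\kappa(y)\coloneqq\sum_{|z|<R}K_z\,\chi(y-z)\, .
\end{equation*}
The matrices~$\nu(y)$ are positive semidefinite. The steps have length at most~$\rho$, so $\tr\nu\leq Cu$.

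We next bound~$\nu$ from below, collecting the steps by the site at which they start. Since $\mathcal E$ spans~$\R^2$, the definition~\eqref{eq:defect} gives, for every unit vector~$v$,
\begin{equation*}
\sum_{i\leq\ell(z)}(v\cdot\xi_z(i))^2\geq\bigl(\eps\ell(z)-K_z\bigr)_+\sum_{e\in\mathcal E}(v\cdot e)^2\geq c\bigl(\eps\ell(z)-K_z\bigr)\, .
\end{equation*}
Multiplying by $\chi(y-z)$ and summing over~$z$ gives
\begin{equation}\label{eq:elliptic}
v\cdot\nu(y)v\geq cu(y)-C\kappa(y)\, .
\end{equation}
Also $\|\ell\|_2\leq C\|u\|_2$, since $u\geq c\ell(z)$ on~$C_z$. By the Cauchy--Schwarz inequality and stationarity,
\begin{equation*}
\E\|\kappa\|_2^2\leq C\sum_{|z|<R}\E K_z^2\leq CR^2\, .
\end{equation*}

Now convolve~\eqref{eq:dynkin} with~$\chi$. Since $\|g\|_2\leq CR$ and $\|p_{R^2}*\mu\|_2\leq C\Sigma/R\leq CR$, we obtain
\begin{equation}\label{eq:smoothed}
\mathcal T\nu=\chi*M+F\qquad\text{with}\qquad\|F\|_2\leq CR\, .
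\end{equation}
Lemma~\ref{lem:cordes} gives $\|\ell\|_2\leq C(\|\kappa\|_2+\|M\|_2+R)$. Squaring and using~\eqref{eq:isometry} proves the first bound.

For the second bound, take $E_\omega$ in~\eqref{eq:elliptic}, in~\eqref{eq:smoothed} and in $\tr\nu\leq Cu$. The martingale term disappears, so Lemma~\ref{lem:cordes}, applied to~$E_\omega\nu$, gives $\|E_\omega\ell\|_2\leq C(\|E_\omega\kappa\|_2+R)$. Jensen's inequality finishes the proof.
\end{proof}

\section{Hitting small balls}\label{sec:hitting}

We turn to step~2, which uses no ellipticity. For integers $s\geq1$ and $z\in\Z^2$, let
\begin{equation*}
h_s(z)\coloneqq P_\omega\bigl(Z_j\in B(z,2^s)\text{ for some }j<\tau\bigr)\, .
\end{equation*}

\begin{proposition}\label{prop:hitting}
For every balanced environment and all integers $1\leq s\leq S+1$,
\begin{equation*}
\sum_{z\in\Z^2}h_s(z)\leq\frac{CR^2}{S+2-s}\, .
\end{equation*}
In particular, $E_\omega|A|\leq CR^2/S$.
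\end{proposition}

For real $R\geq2$, let $\mathcal M(R)$ be the class of martingales $X_0=0,X_1,\ldots,X_N$ in~$\R^2$, of any finite length~$N\geq1$, such that $|\eta_j|\leq1$ and $|X_j|\leq R$ for all~$j$. Every such martingale satisfies $\E\Sigma=\E|X_N|^2\leq R^2$.

\subsection{The first departures from each cell}

The next lemma says that only a small part of the quadratic variation can come from the first~$\lambda$ departures from the cells, as long as $\lambda$ is much smaller than $\log R$.

\begin{lemma}\label{lem:first}
Let $X\in\mathcal M(R)$ and $\lambda\geq1$. For $j<N$, let $I_j\in\{0,1\}$ be measurable with respect to the past at time~$j$. Suppose that each cell contains~$X_j$ for at most~$\lambda$ indices~$j$ with $I_j=1$. Then
\begin{equation*}
\E\sum_{j<N}I_j|\eta_j|^2\leq CR^2\Bigl(\frac{\lambda}{\log R}\Bigr)^{1/3}\, .
\end{equation*}
\end{lemma}

\begin{proof}
Denote the left side by~$V$, let $L\coloneqq\log R$, and put
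\begin{equation*}
M'(y)\coloneqq\sum_{j<N}I_j\,\eta_j\cdot\nabla g(X_j-y)\, .
\end{equation*}
Orthogonality of martingale differences and~\eqref{eq:green} give
\begin{equation}\label{eq:pairing}
\E\int MM'=\E\|M'\|_2^2=\gamma V\, .
\end{equation}
By the hypothesis on the cells and the last bound in~\eqref{eq:green}, the quadratic variation $[M'(y)]$ is at most $C\lambda L$. The inequality of \citet{Burkholder1973} bounds the fourth moment of a martingale by a constant times the second moment of its quadratic variation. Hence
\begin{equation}\label{eq:fourth}
\E\|M'\|_4^4\leq C\int\E[M'(y)]^2\dd y\leq C\lambda L\int\E[M'(y)]\dd y\leq C\lambda L^2V\, .
\end{equation}

Let $D$ be the left side of~\eqref{eq:dynkin}. By~\eqref{eq:dynkin}, \eqref{eq:green} and~\eqref{eq:isometry}, $\E\|D\|_2^2\leq CR^2L$. By~\eqref{eq:weak}, $|\{|D|>t\}|\leq C\Sigma/t$. Use the second bound where $|D|\leq L$ and the first where $|D|>L$, to get
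\begin{equation}\label{eq:fourthirds}
\E\int|D|^{4/3}\leq CL^{1/3}\,\E\Sigma+L^{-2/3}\,\E\|D\|_2^2\leq CR^2L^{1/3}\, .
\end{equation}

Substitute $M=D-g+g(X_N-\cdot)$ into~\eqref{eq:pairing}. Apply the Cauchy--Schwarz inequality to the terms containing~$g$, and H\"older's inequality with \eqref{eq:fourth} and~\eqref{eq:fourthirds} to the term containing~$D$. The result is
\begin{equation*}
cLV\leq CR(LV)^{1/2}+C\bigl(R^2L^{1/3}\bigr)^{3/4}\bigl(\lambda L^2V\bigr)^{1/4}\, .
\end{equation*}
So either $V\leq CR^2/L$ or $V\leq CR^2(\lambda/L)^{1/3}$. The first bound implies the second, since $\lambda\geq1$ and $L\geq\log2$.
\end{proof}

\subsection{A recursion over scales}

Applying Lemma~\ref{lem:first} at the scale~$\sqrt R$ improves the exponent of the logarithm from $1/3$ to~$1$.

\begin{lemma}\label{lem:area}
Every $X\in\mathcal M(R)$ satisfies $\E\bigl|\bigcup_{j\leq N}B(X_j,1)\bigr|\leq CR^2/\log R$.
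\end{lemma}

\begin{proof}
Let $a(R)$ be $R^{-2}$ times the supremum of the expected area over $\mathcal M(R)$. Then $0<a(R)\leq8$. Fix $r\geq2$, an integer $\lambda\geq1$, and $X\in\mathcal M(r^2)$, which we consider in its own filtration.

Let $T_0\coloneqq0$, and let $T_{i+1}$ be the first time $j>T_i$ with $|X_j-X_{T_i}|\geq r-1$, or~$N$ if there is none. If $T_i<N$, call the path during $[T_i,T_{i+1}]$ the $i$th piece. Given the past at time~$T_i$, this piece, translated to the origin and kept constant after its end, belongs to~$\mathcal M(r)$. The process $Y_i\coloneqq X_{T_i}/r$ also belongs to~$\mathcal M(r)$, and each piece other than the last gives it a step of length at least~$1/2$.

Let $I_i\coloneqq1$ if $T_i<N$ and the cell containing~$Y_i$ contains $Y_{i'}$ for fewer than~$\lambda$ indices $i'<i$, and let $I_i\coloneqq0$ otherwise. Put $J\coloneqq\sum_iI_i$. Lemma~\ref{lem:first} for~$Y$ gives
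\begin{equation*}
\E J\leq1+4\,\E\sum_iI_i|Y_{i+1}-Y_i|^2\leq Cr^2\Bigl(\frac\lambda{\log r}\Bigr)^{1/3}\, .
\end{equation*}

The unit balls around the pieces with $I_i=1$ cover an expected area of at most $r^2a(r)\,\E J$. Every other piece starts in a square~$rC_z$ in which $\lambda$ pieces with $I_i=1$ have started. There are at most $J/\lambda$ such squares, and the unit balls around all the pieces starting in one of them cover an area of at most~$Cr^2$. Dividing by~$r^4$, we find that
\begin{equation*}
a(r^2)\leq C\Bigl(a(r)+\frac1\lambda\Bigr)\Bigl(\frac\lambda{\log r}\Bigr)^{1/3}\, .
\end{equation*}
Choose $\lambda\coloneqq\lceil1/a(r)\rceil\leq9/a(r)$, and write $b(r)\coloneqq a(r)\log r$. The inequality becomes
\begin{equation*}
b(r^2)\leq C_1b(r)^{2/3}
\end{equation*}
with an absolute constant~$C_1$. Every $R\geq2$ is obtained from a number in $[2,4)$ by repeated squaring, and $b\leq8\log4$ on that interval. By induction, $b(R)\leq\max\{C_1^3,8\log4\}$.
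\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hitting}]
Let $r\coloneqq(\rho+1)2^s$. If the walk enters $B(z,2^s)$ before time~$\tau$, then the cell~$C_z$ lies in $\bigcup_{j\leq\tau}B(Z_j,r)$. Since $|Z_j|\leq R+\rho$ for $j\leq\tau$, the martingale $Z_{\min\{j,\tau\}}/r$ belongs to $\mathcal M(2^{S+2-s})$. Lemma~\ref{lem:area} gives
\begin{equation*}
\sum_zh_s(z)\leq\frac{Cr^2\,4^{S+2-s}}{S+2-s}\leq\frac{CR^2}{S+2-s}\, .
\end{equation*}
The bound on $E_\omega|A|$ follows from the case $s=1$.
\end{proof}

\section{Certificates for large local times}\label{sec:certificates}

In step~3 we show that, if recurrence fails, then a large local time at~$z$ forces a rare event for the stacks around~$z$.

\begin{proposition}\label{prop:certificate}
Assume the hypotheses of Theorem~\ref{thm:recurrence}, and let $\omega$ be ergodic. Suppose that, for some $k\geq1$, the walk returns to the origin fewer than $k$~times with positive probability. Then for every $\delta>0$ there exist $\Lambda,s_0<\infty$ and random variables $\sigma(z)\in\{1,2,\ldots,\infty\}$, defined from the stacks in a translation-covariant way and not depending on~$S$, with the following properties.
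\begin{enumerate}[label=\textup{(\roman*)}]
\item \underline{\emph{Locality}}: for finite~$s$, the event $\{\sigma(z)=s\}$ depends only on the stacks in $B(z,2^s)$.
\item \underline{\emph{Rarity}}: $\P(\sigma(z)<\infty)\leq\delta$.
\item \underline{\emph{Large local times}}: if $S\geq s_0$ and $\ell(z)>\Lambda$, then $\sigma(z)\leq S+1$.
\end{enumerate}
\end{proposition}

The proof rests on a deterministic comparison of two walks that read the same stacks.

\begin{lemma}\label{lem:abelian}
If $\ell_n(x)>k$, then the walk from~$x$ returns to~$x$ at least $k$~times before it leaves~$A_n$.
\end{lemma}

\begin{proof}
Let $t<n$ be the time of the $(k+1)$st visit of~$Z$ to~$x$. Mark the instructions that $Z$ uses before time~$t$. These are the first $\ell_t(v)$ instructions at each site~$v$, and $\ell_t(x)=k$. If $v\neq x$, then $Z_t\neq v$, so at most $\ell_t(v)$ marked instructions lead to~$v$.

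Run the walk from~$x$ until it first needs an unmarked instruction, which happens because only finitely many are marked. Let $v$ be its position at that moment. It has left~$v$ exactly $\ell_t(v)$ times, so it is making its $(\ell_t(v)+1)$st visit to~$v$. If $v\neq x$, then it arrived at~$v$ by $\ell_t(v)+1$ distinct marked instructions, which is impossible. Hence $v=x$, and the walk has returned $k$~times. Every site that it has left carries a marked instruction, and so belongs to~$A_n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:certificate}]
The stack at~$z$ can be realized as a fixed function of~$\omega_z$ and of a uniform variable~$U_z$, where the $U_z$ are i.i.d.\ and independent of~$\omega$. The product of an ergodic system and an i.i.d.\ field is ergodic, so the field of stacks is ergodic. Therefore, almost surely, there is a site~$x$ such that the walk from~$x$ returns fewer than $k$~times. Choose~$r$ such that $B(0,r)$ contains such a site with probability at least $1-\delta/2$.

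Choose~$J$ such that every site of $B(0,r)$ is a sum of at most~$J$ elements of~$\mathcal E$. Choose an integer~$s_0\geq1$ with $2^{s_0}>\max\{r,J\rho\}$. Since the defects are almost surely finite, we can then choose~$K_*$ such that the event
\begin{equation*}
G(z)\coloneqq\bigl\{K_v\leq K_*\text{ for every site }v\in B(z,2^{s_0})\bigr\}
\end{equation*}
has probability at least $1-\delta/2$.

Off~$G(z)$, let $\sigma(z)\coloneqq s_0$. On~$G(z)$, let $\sigma(z)$ be the least $s\geq s_0$ such that, for every site $x\in B(z,r)$, the walk from~$x$ returns $k$~times before leaving $B(z,2^s)$; put $\sigma(z)\coloneqq\infty$ if there is no such~$s$. Properties (i) and~(ii) are immediate.

Property~(iii) is clear off~$G(z)$, so assume that $G(z)$ holds. Each use of an instruction~$e$ at~$v$ before time~$\tau$ produces a visit to $v+e$, and at most one of these visits occurs at time~$\tau$. So, for every $e\in\mathcal E$,
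\begin{equation*}
\ell(v+e)\geq\eps\ell(v)-K_v-1\, .
\end{equation*}
Iterate this at most $J$~times, starting from~$z$; the sites involved lie in $B(z,2^{s_0})$. For a sufficiently large~$\Lambda$, depending only on $\eps$, $J$, $K_*$ and~$k$, the inequality $\ell(z)>\Lambda$ then implies $\ell(x)>k$ for every site $x\in B(z,r)$. By Lemma~\ref{lem:abelian}, the walk from each such~$x$ returns $k$~times within~$A$. Since $z\in A\subset B(0,R)$, we have $A\subset B(z,2^{S+1})$, and thus $\sigma(z)\leq S+1$.
\end{proof}

\section{Recurrence}\label{sec:recurrence}

We now complete step~4 and prove Theorem~\ref{thm:recurrence}. The main task is the following estimate, whose constant does not depend on $k$ or~$\delta$.

\begin{lemma}\label{lem:few}
Let $0<\delta<1$, and let the hypotheses and~$\Lambda$ be as in Proposition~\ref{prop:certificate}. For infinitely many~$S$, the set
\begin{equation*}
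W\coloneqq\bigl\{z\in\Z^2\cap B(0,R):P_\omega(\ell(z)>\Lambda)>5\delta^{1/2}/S\bigr\}
\end{equation*}
satisfies $\E|W|\leq C\delta^{1/4}R^2$.
\end{lemma}

\begin{proof}
Let $\pi_s(z)\coloneqq P_\omega(\sigma(z)=s)$ for finite $s\geq1$. The event that the walk enters $B(z,2^s)$ before time~$\tau$ depends only on the stacks outside this ball. By locality, it is independent of $\{\sigma(z)=s\}$ under~$P_\omega$. Proposition~\ref{prop:certificate}\,(iii) therefore gives, for $S\geq s_0$,
\begin{equation}\label{eq:product}
P_\omega(\ell(z)>\Lambda)\leq\sum_{s=1}^{S+1}\pi_s(z)h_s(z)\, .
\end{equation}

From now on, let $z$ be uniform on $\Z^2\cap B(0,R)$ and independent of~$\omega$, and omit it from the notation. By stationarity, the law of the sequence $(\pi_s)_{s\geq1}$ does not depend on~$S$. Propositions~\ref{prop:certificate} and~\ref{prop:hitting} give
\begin{equation}\label{eq:means}
\E\sum_{s\geq1}\pi_s\leq\delta\qquad\text{and}\qquad\E h_s\leq\frac C{S+2-s}\quad\text{for }1\leq s\leq S+1\, .
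\end{equation}
The variables $\pi_s$ and~$h_s$ may be correlated through the environment. We therefore bound~\eqref{eq:product} in probability rather than in mean.

\emph{Choice of~$S$.} For integers $m\geq2$ and $s\in\Z$, let $\pi_s^m\coloneqq\pi_s$ if $2^{m-1}<s\leq2^{m+1}$, and $\pi_s^m\coloneqq0$ otherwise. Put $w_m\coloneqq\E\sum_s\pi^m_s$. Each~$s$ is counted for at most two values of~$m$, so $\sum_mw_m\leq2\delta$. Since $\sum_m1/m$ diverges, $mw_m\leq\delta$ for infinitely many~$m$. Fix such an~$m$ with $2^m\geq s_0$, and define
\begin{equation*}
\pi^*_S\coloneqq\max_{v\geq1}\frac1v\sum_{s=S+2-v}^{S+1}\pi^m_s\qquad\text{and}\qquad t\coloneqq\frac{\delta^{3/4}}{m2^m}\, .
\end{equation*}
The Hardy--Littlewood maximal inequality on~$\Z$ states that the number of integers~$S$ with $\pi_S^*>t$ is at most $Ct^{-1}\sum_s\pi_s^m$. Taking expectations,
\begin{equation*}
\sum_{S=2^m}^{2^{m+1}-1}\P(\pi_S^*>t)\leq\frac{Cw_m}t\leq C2^m\delta^{1/4}\, .
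\end{equation*}
So we can fix~$S$ with $2^m\leq S<2^{m+1}$ and
\begin{equation}\label{eq:goodS}
\P(\pi_S^*>t)\leq C\delta^{1/4}\, .
\end{equation}

\emph{Small scales.} Since $h_s$ is nondecreasing in~$s$,
\begin{equation*}
S\sum_{s\leq2^{m-1}}\pi_sh_s\leq\Bigl(\sum_{s\geq1}\pi_s\Bigr)\bigl(Sh_{2^{m-1}}\bigr)\, .
\end{equation*}
By~\eqref{eq:means}, the two factors have means at most $\delta$ and~$C$. By Markov's inequality, they are at most $\delta^{3/4}$ and~$\delta^{-1/4}$ outside an event of probability $C\delta^{1/4}$. Their product is then at most~$\delta^{1/2}$.

\emph{Large scales.} Group the integers $2^{m-1}<s\leq S+1$ according to the integer $j\geq0$ with $2^j\leq S+2-s<2^{j+1}$. In the $j$th group, $h_s\leq h_{S+2-2^j}$, and the weights $\pi_s=\pi^m_s$ sum to at most $2^{j+1}\pi_S^*$. Hence
\begin{equation*}
\sum_{2^{m-1}<s\leq S+1}\pi_sh_s\leq2\pi_S^*H\, ,\qquad\text{where}\quad H\coloneqq\sum_{j\geq0:\,2^j\leq S+1}2^jh_{S+2-2^j}\, .
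\end{equation*}
The sum defining~$H$ has at most $m+2$ terms, and each has mean at most~$C$ by~\eqref{eq:means}. So $\P(H>m\delta^{-1/4})\leq C\delta^{1/4}$. Together with~\eqref{eq:goodS}, this shows that, outside an event of probability $C\delta^{1/4}$,
\begin{equation*}
S\sum_{2^{m-1}<s\leq S+1}\pi_sh_s\leq2\cdot2^{m+1}\cdot t\cdot m\delta^{-1/4}=4\delta^{1/2}\, .
\end{equation*}

Inserting both bounds in~\eqref{eq:product} gives $\P(z\in W)\leq C\delta^{1/4}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recurrence}]
Almost every ergodic component of the law of~$\omega$ satisfies the hypotheses, so we may assume that $\omega$ is ergodic. Suppose that, for some~$k$, the walk returns to the origin fewer than $k$~times with positive probability. Let $0<\delta<1$, and take $\Lambda$, $S$ and~$W$ from Lemma~\ref{lem:few}.

Either $\tau=R^2$ or $|Z_\tau|\geq R$, and the martingale property gives $\E|Z_\tau|^2\leq\rho^2\,\E\tau$. Therefore
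\begin{equation}\label{eq:time}
\E\sum_z\ell(z)=\E\tau\geq\frac{R^2}{1+\rho^2}\, .
\end{equation}
We bound the same sum from above, in three parts. The set~$W$ depends only on~$\omega$, so the Cauchy--Schwarz inequality and the second bound in Proposition~\ref{prop:moments} give
\begin{equation*}
\E\sum_{z\in W}\ell(z)=\E\sum_{z\in W}E_\omega\ell(z)\leq\bigl(\E|W|\bigr)^{1/2}\bigl(\E\|E_\omega\ell\|_2^2\bigr)^{1/2}\leq C\delta^{1/8}R^2\, .
\end{equation*}
By the definition of~$W$, the expected number of sites $z\notin W$ with $\ell(z)>\Lambda$ is at most $C\delta^{1/2}R^2/S$. So the first bound in Proposition~\ref{prop:moments} gives
\begin{equation*}
\E\sum_{z\notin W}\ell(z)\ind_{\{\ell(z)>\Lambda\}}\leq\Bigl(\frac{C\delta^{1/2}R^2}S\Bigr)^{1/2}\bigl(CR^2S\bigr)^{1/2}\leq C\delta^{1/4}R^2\, .
\end{equation*}
Finally, by Proposition~\ref{prop:hitting},
\begin{equation*}
\E\sum_z\ell(z)\ind_{\{\ell(z)\leq\Lambda\}}\leq\Lambda\,\E|A|\leq\frac{C\Lambda R^2}S\, .
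\end{equation*}
Comparing with~\eqref{eq:time}, we obtain
\begin{equation*}
\frac1{1+\rho^2}\leq C\delta^{1/8}+\frac{C\Lambda}S
\end{equation*}
for infinitely many~$S$. Here $\Lambda$ does not depend on~$S$, and $C$ does not depend on~$\delta$. Letting $S\to\infty$ and then $\delta\to0$ gives a contradiction.

Thus the walk almost surely visits the origin infinitely often. Almost surely every defect is finite, so every stack contains every $e\in\mathcal E$ infinitely often. If $v$ is visited infinitely often, then so is $v+e$ for each $e\in\mathcal E$. Every site is a sum of elements of~$\mathcal E$, and the theorem follows.
\end{proof}

\section{Special cases and deterministic environments}

It remains to deduce Theorems~\ref{thm:classes} and~\ref{thm:most} from Theorem~\ref{thm:recurrence}.

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
Part~(i) is the case $m_z=0$ of part~(ii). For part~(ii), fix $e\in\mathcal E$, and let $N_n$ be the number of indices $m_0<i\leq m_0+n$ with $\xi_0(i)=e$. Each of these instructions equals~$e$ with conditional probability at least~$2\eps$. Azuma's inequality gives, for $n\geq1$ and $t\geq0$,
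\begin{equation*}
P_\omega(N_n\leq\eps n-t)\leq\exp\Bigl(-\frac{(\eps n+t)^2}{2n}\Bigr)\leq e^{-\eps t-\eps^2n/2}\, .
\end{equation*}
Summing over $n$ and~$e$ gives $P_\omega(K_0>\eps m_0+t)\leq C(\eps,\mathcal E)e^{-\eps t}$. Hence $\E K_0^2<\infty$.

For part~(iii), let $\mathcal E$ consist of the four unit vectors. The label at a site changes only when the walk departs from it. So, given the initial labels, the steps can be read from independent stacks, and the laws of these stacks form a stationary balanced environment. If $0<q<1$, then every unit vector has conditional probability at least $\min\{q,1-q\}/2$, and part~(i) applies. If $q=1$, then the axes alternate along each stack, and the signs are independent and uniform. Applying the bound above to the odd and to the even indices shows that the defect with $\eps=1/8$ has an exponential tail, so Theorem~\ref{thm:recurrence} applies.
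\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:most}]
Balance and ellipticity of a law on~$\mathcal D^{\mathbb N}$ are linear equalities and weak inequalities for the probabilities of cylinder sets. So the set~$\Omega$ of balanced environments with all instructions elliptic is compact and metrizable in the product of the weak topologies. Let $f_n(\omega)$ be the $P_\omega$-probability that the walk from the origin returns at least $k$~times in $n$~steps. The functions~$f_n$ are continuous on~$\Omega$ and nondecreasing in~$n$.

Suppose that the theorem fails. Then for every~$n$ there are $\omega^n\in\Omega$ and a square~$Q_n$ of side at least~$n$ that violate its conclusion. Let $\alpha_n$ be the law of~$\omega^n$ seen from a uniform site of~$Q_n$, so that $\int f_n\dd\alpha_n<1-\delta$. A subsequence of~$(\alpha_n)$ converges weakly to a law~$\alpha$ on~$\Omega$, and $\alpha$ is stationary because the sides of the squares tend to infinity. By monotonicity and continuity, $\int f_j\dd\alpha\leq1-\delta$ for every~$j$. But Theorem~\ref{thm:classes}\,(i) gives $\int f_j\dd\alpha\to1$ as $j\to\infty$, a contradiction.
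\end{proof}

\end{document}
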